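\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in,a4paper]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Kb}{\overline{K}}
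\newcommand{\Bb}{\overline{B}}
\newcommand{\Ub}{\overline{U}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Shaf}{Shaf}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\title[Pointed families of non-uniruled varieties]{Finiteness of pointed families of non-uniruled varieties: a birational Shafarevich theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a pointed complex curve $(B,0)$ and a smooth projective variety $X$ with a good minimal model. By the recently announced abundance theorem, $X$ may be any non-uniruled variety. We prove that the varieties over $\CC(B)$ which, up to birational equivalence, have good reduction along $B$ and reduce to $X$ at $0$ fall into finitely many geometric birational classes. No polarization, Hilbert polynomial or deformation type is prescribed, and every Kodaira dimension $\kappa\ge0$ is allowed. When $X$ is of general type, finiteness holds over $\CC(B)$ itself. The main step produces a polarization of bounded degree on a minimal model, and replaces Zarhin's trick and the Kuga--Satake construction. Examples show that in general the conclusion has to be both geometric and birational.
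\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The pointed Shafarevich conjecture for polarized varieties}
By the theorem of Par\v{s}in and Arakelov, a complex curve $B$ carries only finitely many non-isotrivial smooth families of curves of a given genus $g\ge2$. Families of higher-dimensional varieties can deform, so one also prescribes the fiber over a point $0\in B$. A variety $U$ is called \emph{geometrically hyperbolic} if for all $(B,0)$ and all $u\in U$ there are only finitely many morphisms $(B,0)\to(U,u)$.

Javanpeykar, Sun and Zuo \cite{JSZ} conjectured this property for moduli of polarized manifolds with semiample canonical bundle. It is known in the presence of a quasi-finite period map \cite{JL}. Without one, finiteness was proved when sufficiently many fibers are prescribed \cite{JSZ}, and when $u$ avoids a proper closed subset \cite{JLSZ}. For the underlying boundedness theorems see \cite{KL,Shentu}. All these results start from a parameter space of finite type.

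\subsection{Removing the polarization}
Fu, Li, Takamatsu and Zou \cite{FLTZ} asked what remains true when no polarization is fixed. They proved finiteness of the generic fibers of pointed locally trivial families of $\QQ$-factorial terminal primitive symplectic varieties, assuming non-isotriviality when $b_2=4$. The difficulty is that one variety can deform in infinitely many directions, each preserving a different polarization. Their proof, like that of its arithmetic counterpart \cite{FLTZ22}, passes to abelian varieties by a uniform Kuga--Satake construction and returns by a Torelli theorem. Neither tool is available for arbitrary varieties.

\subsection{A birational Shafarevich problem}
The question has a natural formulation for all varieties. Let $B$ be a smooth connected complex curve, not necessarily projective. Let $0\in B$ and $K=\CC(B)$. A smooth projective geometrically connected $K$-variety $V$ has \emph{good reduction} at $b\in B$ if it is $K$-birational to the generic fiber of a smooth projective $\cO_{B,b}$-scheme. The special fiber is a \emph{reduction} of $V$ at $b$. For a smooth projective complex variety $X$, put
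\[
\Shaf(B,X)=\left\{V\ \middle|\ \begin{array}{l}V\text{ has good reduction at every }b\in B,\text{ and}\\ \text{some reduction at $0$ is birational to }X\end{array}\right\}.
\]
The models at different points need not have isomorphic generic fibers. Even their Betti numbers are unbounded.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $X$ be a smooth projective complex variety with a good minimal model. Then the varieties $V_{\Kb}$, for $V\in\Shaf(B,X)$, fall into finitely many birational classes over $\Kb$.
\end{theorem}

The hypothesis holds for varieties of general type \cite{BCHM}, and for resolutions of varieties with canonical singularities and semiample canonical class. According to the recent preprints \cite{OAI,HJL}, it holds for every non-uniruled variety. Our proofs do not use these two preprints.

Often the algebraic closure can be replaced by a fixed finite extension.

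\begin{theorem}\label{thm:twists}
In Theorem \ref{thm:main}, suppose that $H^1(X,\cO_X)=0$. Then there is a finite \'etale cover $B'\to B$ such that the members of $\Shaf(B,X)$ fall into finitely many birational classes over $\CC(B')$. If $X$ is of general type, with any irregularity, this holds with $B'=B$.
\end{theorem}

The central step is the following bound, which takes the place of Zarhin's trick.

\begin{theorem}\label{thm:bounded}
For $X$ as in Theorem \ref{thm:main} there is a constant $d$ such that, for every $V\in\Shaf(B,X)$, some terminal minimal model of $V_{\Kb}$ has a very ample divisor of degree at most $d$.
\end{theorem}

When a parameter space is given in advance, the remaining steps give the polarized statement.

\begin{corollary}\label{cor:hyp}
Let $\cV\to U$ be a smooth projective family of complex varieties with good minimal models, which is birationally isotrivial over no curve in $U$. Then $U$ is geometrically hyperbolic.
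\end{corollary}

\begin{remark}
(a) Theorem \ref{thm:main} applies to projective families with a simultaneous projective resolution. This includes locally trivial projective families of primitive symplectic varieties, with no condition on $b_2$ or on the singularities.

(b) Our models are projective locally on $B$. The non-projective algebraic spaces allowed in \cite{FLTZ} are not treated here.

(c) Unlike in \cite{FLTZ}, one cannot expect finitely many isomorphism classes, or finiteness over $K$, for general $X$. See Section \ref{sec:examples}.
\end{remark}

\begin{question}
Can one take $B'=B$ in Theorem \ref{thm:twists} whenever $H^1(X,\cO_X)=0$?
\end{question}

Applied to isotrivial families, a positive answer would show that $\Bir(X)$ has finitely many conjugacy classes of involutions. For Calabi--Yau manifolds this is predicted by the Kawamata--Morrison cone conjecture.

\subsection{Strategy of proof}
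In Section \ref{sec:families} we show that the second cohomology of the regular locus of a terminal minimal model forms a variation of Hodge structure on all of $B$. Its fiber at $0$ depends only on $X$. By Deligne's finiteness theorem, the projector onto the divisor classes that lift to $V$ has bounded denominators.

In Section \ref{sec:bounded} we restrict this projector to a fiber of the Iitaka fibration and show that it respects the Beauville--Bogomolov decomposition. It is the identity on the Calabi--Yau factors, so no cone conjecture is needed for them. On the abelian and symplectic factors, reduction theory finds a movable class of bounded volume in its image. The lattice argument for the symplectic factors is in the spirit of \cite{MY,FLTZ}. A theorem of Jiang, Jiao and Zhu \cite{JJZ} then gives Theorem \ref{thm:bounded}.

Sections \ref{sec:hodge} and \ref{sec:finite} pass from boundedness to finiteness. Smooth models need not deform when the birational class does, so we extract from them a growth condition that does deform. It concerns the Higgs bundles of Viehweg and Zuo \cite{VZ01,VZ03}. It yields a version of their degree bound, and also a maximum principle for norms of pluricanonical forms. The use of iterated Higgs fields in an Ahlfors lemma goes back to \cite{VZ03}; see also \cite{TY,Deng}. Together with Serebrennikov's constructibility theorem \cite{Ser}, the maximum principle rules out pointed deformations.

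\subsection*{Conventions}
We fix $X$ with a good minimal model and put $n=\dim X\ge1$. We write $\Bb$ for the smooth compactification of $B$. Algebraic results stated over $\CC$ also apply over $\Kb$, as the two fields are abstractly isomorphic. A class is \emph{movable} if it lies in the closed movable cone.

We often use \cite[Theorem 1.2]{HMX}: if one fiber of a smooth projective family over a smooth connected base has a good minimal model, then so do all fibers, and the family has a good minimal model over the base. In particular, all reductions of a member of $\Shaf(B,X)$ have good minimal models.

\section{Minimal models in smooth families}\label{sec:families}

\subsection{A birational lattice}
For a projective variety $M$ with terminal singularities, put
\[
\Lambda(M)=H^2(M_{\reg},\ZZ)/\text{torsion}.
\]
The singular locus has codimension at least $3$. Hence $\Lambda(M)_\QQ=IH^2(M,\QQ)$ is a polarizable pure Hodge structure of weight $2$. By purity, $H^2(M',\QQ)\to\Lambda(M)_\QQ$ is onto whenever $M'$ is a smooth compactification of an open subset of $M_\reg$ with complement of codimension at least $2$.

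Let $\Cl(M)\subset\Lambda(M)$ be the group of Hodge classes. These are the classes of Weil divisors, by the Lefschetz $(1,1)$-theorem on $M'$ and the Kummer sequence on $M_\reg$. The space $\Cl(M)_\RR$ is $N^1$ of any small $\QQ$-factorialization, so volumes and movable classes make sense. All these notions are invariant under isomorphisms in codimension one. They therefore agree on birational terminal minimal models.

A \emph{terminal family} is a flat projective morphism $\cM\to\Delta$, to a pointed smooth curve or a disc, whose fibers are terminal varieties. Its smooth locus is denoted by $\cM^\sm$.

\begin{lemma}\label{lem:surfaces}
Let $\cM\to\Delta$ be a terminal family over a sufficiently small disc.
\begin{enumerate}
\item If a class in $H^2(\cM^\sm,\QQ)$ restricts to zero in $\Lambda(M_t)_\QQ$ for one $t$, it does so for all $t$.
\item If $H^2(\cM^\sm,\QQ)\to\Lambda(M_t)_\QQ$ is onto for all $t$, then the lattices $\Lambda(M_t)$ form a local system. Its flat rational sections are the restrictions of classes on $\cM^\sm$.
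\end{enumerate}
\end{lemma}

\begin{proof}
In relative dimension at most $2$ the family is smooth. Otherwise a general linear section is a smooth projective family of surfaces $\Sigma_t\subset M_{t,\reg}$. The pair $(M_{t,\reg},\Sigma_t)$ is $2$-connected by the Lefschetz theorem for smooth quasi-projective varieties \cite[II.1.2]{GM}. So $\Lambda(M_t)$ is a primitive sublattice of the constant lattice $H^2(\Sigma_t,\ZZ)/\text{torsion}$. Both statements follow.
\end{proof}

\begin{lemma}\label{lem:mmp}
Let $\cX$ be smooth and projective over a pointed smooth curve, and suppose that $X_0$ has a good minimal model. After shrinking the curve, a relative minimal model program gives a terminal family $\cM$ with relatively semiample canonical class. The map $\cM\dashrightarrow\cX$ is an open embedding on a subset whose complement has codimension at least $2$ in every fiber.
\end{lemma}

\begin{proof}
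Since a good minimal model exists, the program with scaling terminates with one. Only the central fiber needs discussion. The program is also one for the plt pair $(\cX,X_0)$, so $M_0$ is normal and birational to $X_0$.

Let $\cM^\circ\subset\cM$ be the open set over which all steps are isomorphisms. By the negativity lemma and adjunction, every divisor $E$ over $X_0$ satisfies
\[
a(E,M_0)\ge a(E,X_0)\ge0,
\]
and the first inequality is strict if the center of $E$ is disjoint from $\cM^\circ$. Hence $M_0\setminus\cM^\circ$ contains no divisor of $M_0$, and $M_0$ is terminal.
\end{proof}

From now on $M$ is a fixed terminal minimal model of $X$.

\begin{proposition}\label{prop:vhs}
For $V\in\Shaf(B,X)$, the lattices $\Lambda$ of the minimal models of its reductions form a polarizable integral variation of Hodge structure $\boldsymbol\Lambda_V$ on $B$. Its fiber at $0$ is $\Lambda(M)$.
\end{proposition}

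\begin{proof}
Near $b\in B$ choose a smooth projective model $\cX$, apply Lemma \ref{lem:mmp}, and restrict to a small disc. We get a map
\[
H^2(X_t,\QQ)=H^2(\cX,\QQ)\longrightarrow H^2(\cM^\circ,\QQ)=H^2(\cM^\sm,\QQ).
\]
Its composite with restriction to $\Lambda(M_t)_\QQ$ is a surjection of Hodge structures. By Lemma \ref{lem:surfaces}, the $\Lambda(M_t)$ form a quotient variation.

Any two such relative minimal models have generic fibers that are isomorphic in codimension one. So these variations glue over $B$. A polarization over a Zariski open subset extends as a flat non-degenerate form, and remains a polarization by continuity.
\end{proof}

\subsection{The projector onto divisor classes that lift}
A polarizable rational variation of weight $2$ over a connected base splits as $\mathbf A\oplus\mathbf T$. At a very general point, $\mathbf A$ is the space of Hodge classes and $\mathbf T$ is the transcendental part. We call the projection onto $\mathbf A$ the \emph{algebraic projector}. It commutes with morphisms of polarizable variations and with non-constant base change of curves.

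Let $e_V$ be the algebraic projector of $\boldsymbol\Lambda_V$, acting on $\Lambda(M)_\QQ$, and put
\[
N_V=\Lambda(M)\cap\operatorname{im}e_V\subset\Cl(M).
\]
Let $\cM$ be a relative minimal model of $V$ near $0$, as in Lemma \ref{lem:mmp}. A class in $N_V$ is represented by a Weil divisor on a very general fiber. It is therefore represented by a Weil divisor on $\cM$ after a finite base change.

\begin{proposition}\label{prop:deligne}
After replacing $(B,0)$ by a finite \'etale cover, there is an integer $\delta>0$ such that for all $V\in\Shaf(B,X)$:
\begin{enumerate}
\item $\Gal(\Kb/K)$ acts trivially on the group $\Cl$ of a minimal model of $V_{\Kb}$;
\item $\delta\, e_V(\Cl(M))\subset N_V$.
\end{enumerate}
\end{proposition}

\begin{proof}
Pass to the cover on which all homomorphisms $\pi_1(B)\to\mathrm{GL}(\Lambda(M)/3)$ become trivial. The Galois action in (1) is the monodromy of the primitive sublattice $\mathbf A\cap\boldsymbol\Lambda_V$. It has finite image and is trivial modulo $3$, so it is trivial.

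The monodromy of $\boldsymbol\Lambda_V\otimes\QQ$ is semisimple. By Deligne's theorem \cite{Del}, only finitely many rational local systems of given rank on $B$ underlie polarizable integral variations. By the Jordan--Zassenhaus theorem, the integral local systems $\boldsymbol\Lambda_V$ also form finitely many isomorphism classes. So the equivariant projection $p_V$ onto the invariants has denominator dividing a fixed $\delta$.

The map $p_V$ is the identity on $\mathbf A$. By the theorem of the fixed part, it sends a Hodge class of $\mathbf T_0$ into $\mathbf A\cap\mathbf T=0$. Thus $p_V=e_V$ on $\Cl(M)$.
\end{proof}

In proving Theorems \ref{thm:main} and \ref{thm:bounded} we may and do make this replacement.

\subsection{Volumes of movable classes}
The next argument is a standard use of the minimal model program in families; compare \cite{dFH}.

\begin{lemma}\label{lem:volume}
Let $\cG$ be a terminal family over a pointed smooth curve, with $K_\cG\sim_\QQ0$. Let $D$ be a Weil divisor class on $\cG$ whose restriction to $G_0$ is movable and big. Then $D$ has the same volume on the generic fiber as on $G_0$.
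\end{lemma}

\begin{proof}
The pair $(\cG,G_0)$ is plt. On a small $\QQ$-factorialization the central fiber is normal and crepant over the terminal variety $G_0$, hence small over it. So we may assume that $\cG$ is $\QQ$-factorial. Let $H$ be relatively ample, and put $D_\lambda=\lambda D+(1-\lambda)H$ for $0\le\lambda\le1$. These classes are movable and big on $G_0$.

Suppose that $\lambda$ is rational and that $D_\lambda$ is big on the generic fiber. By \cite{BCHM} a relative $D_\lambda$-minimal model program ends with a model on which $D_\lambda$ is relatively nef. No exceptional locus contains a divisor of the central fiber, since that divisor would be covered by $D_\lambda$-negative curves. Thus all steps are flops. No flop creates a divisor on the central fiber, since it would be a crepant exceptional divisor over a terminal variety.

The central fiber therefore changes by isomorphisms in codimension one. On the last model both volumes equal the same intersection number. So the two volumes agree for such $\lambda$. They are continuous in $\lambda$, and the central one is positive on all of $[0,1]$. Starting from $\lambda=0$, we conclude that they agree on $[0,1]$.
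\end{proof}

\section{Polarizations of bounded degree}\label{sec:bounded}

The goal of this section is the following statement, from which Theorem \ref{thm:bounded} is deduced in \S\ref{ss:proofbounded}.

\begin{proposition}\label{prop:relpol}
Suppose that $\kappa(X)<n$. There is a constant $v$ such that for every $V\in\Shaf(B,X)$, a minimal model of $V_{\Kb}$ carries a Weil divisor whose volume on a very general fiber of the Iitaka fibration lies in $(0,v]$.
\end{proposition}

It suffices to find such a constant for each countable subset of $\Shaf(B,X)$. Fix such a subset, and a relative minimal model $\cM$ near $0$ for each of its members. Choose a countable algebraically closed field $k_0\subset\CC$ over which all these data are defined. In this section \emph{fixed} and \emph{bounded} mean independently of the member $V$.

\subsection{Decomposition of the Iitaka fiber}
Let $M\to Y$ be the Iitaka fibration, let $y\in Y(\CC)$ be generic over $k_0$, and let $G=M_y$. Then $G$ is terminal and $K_G\sim_\QQ0$. The singular Beauville--Bogomolov theorem \cite{Druel,GGK,HP} gives a quasi-\'etale cover
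\[
P=A\times S_1\times\dots\times S_l\times Z\longrightarrow G.
\]
Here $A$ is abelian, the $S_i$ are irreducible symplectic, and $Z$ is a product of irreducible Calabi--Yau varieties of dimension at least $3$. All factors are terminal. We have $H^1(\cO_{S_i})=0$ and $H^1(\cO_Z)=H^2(\cO_Z)=0$, and therefore
\begin{equation}\label{eq:split}
\Cl(P)_\QQ=\NS(A)_\QQ\oplus\bigoplus_i\Cl(S_i)_\QQ\oplus\Cl(Z)_\QQ .
\end{equation}
Let $r\colon\Cl(M)_\QQ\to\Cl(P)_\QQ$ be restriction followed by pull-back, and let $W$ be its image.

The group $\Aut(\CC/k_0(y))$ acts semilinearly on $G$. Let $\Pi$ be the group of all lifts of its elements to the tower of quasi-\'etale covers of $G$. It acts with finite orbits on the direct limit of the spaces $\Cl(-)_\QQ$ over the tower. Summing the conjugates of a divisor shows that the invariants are exactly $W$.

Products of quasi-\'etale covers of the factors of $P$ are cofinal in the tower, so \eqref{eq:split} passes to the limit. A quasi-\'etale map between two such decomposed covers is a product map, up to reordering the factors. Indeed, the tangent sheaf is the sum of a trivial sheaf and of pairwise non-isomorphic stable sheaves of rank at least $2$, which remain stable on covers \cite{GGK}. Hence $\Pi$ preserves the abelian and the Calabi--Yau summand and permutes the symplectic ones. It follows that
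\begin{equation}\label{eq:W}
W=W_A\oplus\bigoplus_J W_J\oplus W_Z ,
\end{equation}
where $J$ runs over the orbits of $\Pi$ on $\{1,\dots,l\}$. We record two consequences.

\begin{enumerate}
\item[(W1)] $W_A$ is the fixed space of a finite group acting on $\NS(A)_\QQ$ and preserving the ample cone.
\item[(W2)] The components $x_i$, $i\in J$, of a class $x\in W_J$ are conjugate under $\Pi$. Thus any one of them determines $x$. If one is movable and big, then all are, and their volumes have fixed ratios.
\end{enumerate}

Let $S_i'\to S_i$ be a small $\QQ$-factorialization. Then $\Lambda(S_i)_\QQ=H^2(S_i',\QQ)$, by \cite[\S12.1]{KM}. This space carries the Beauville--Bogomolov form $q_i$, which we scale to be integral on $\Lambda(S_i)$.

\subsection{Compatibility with the projector}
Fix $V$, and let $\cM\to\cY$ be the relative Iitaka fibration. By invariance of plurigenera, the central fiber of $\cY$ is $Y$. Near $y$ the space $\cY$ is smooth over the base curve, and the Cohen--Macaulay variety $\cM$ is flat over $\cY$.

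Choose an \'etale local section of $\cY$ through $y$ whose image lies in no proper closed subset defined over $k_0$. Pulling back $\cM$ and shrinking gives a terminal family $\cG$ with $K_\cG\sim_\QQ0$. Its geometric generic fiber is a very general Iitaka fiber of $V_{\Kb}$. Its central fiber $G_0$ is isomorphic to $G$ in codimension one.

Let $P_0\to G_0$ be the quasi-\'etale cover corresponding to $P$. The transform on $P$ of an ample divisor of $P_0$ is linearly equivalent to an exterior sum of divisors on the factors. Taking $\operatorname{Proj}$ of its section ring shows that
\[
P_0=A\times\prod_i S_{i,0}\times Z_0,
\]
with factors isomorphic in codimension one to those of $P$.

\begin{lemma}\label{lem:product}
Over a small disc $\Delta$, the cover $P_0\to G_0$ extends to a fiberwise quasi-\'etale cover $\cP\to\cG$. Moreover $\cP$ is a fiber product over $\Delta$ of terminal families $\mathcal A,\cS_i,\mathcal Z$ deforming the factors of $P_0$.
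\end{lemma}

\begin{proof}
The cover is \'etale over $G_{0,\reg}$, so it lifts uniquely to the infinitesimal neighborhoods of $G_{0,\reg}$ in $\cG$. Let $j$ be the inclusion of the regular locus. Since $P_0$ is Cohen--Macaulay and the singular locus of $G_0$ has codimension at least $3$, the functor $R^1j_*$ vanishes on the algebra of the cover. Hence $j_*$ turns the lifts into a compatible system of flat coherent algebras.

Grothendieck's existence theorem and Artin approximation give a finite cover $\cP\to\cG$, flat over the base, with central fiber $P_0$. Nearby fibers are normal, and the branch locus has codimension at least $3$ in each of them. So they are quasi-\'etale covers, and they are terminal.

For projective varieties $F,F'$, write $T^a$ for the cohomology of the tangent complex. Then
\[
T^k(F\times F')=\bigoplus_{a+a'=k}\Bigl(T^a(F)\otimes H^{a'}(\cO_{F'})\ \oplus\ H^{a'}(\cO_F)\otimes T^a(F')\Bigr).
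\]
Suppose that $H^1(\cO_{F'})=T^0(F')=0$. Then $\operatorname{Def}(F)\times\operatorname{Def}(F')\to\operatorname{Def}(F\times F')$ is bijective on tangent spaces and injective on obstructions, so it is an isomorphism. This applies with $F'$ equal to $S_{i,0}$ or $Z_0$, and gives the product decomposition.
\end{proof}

\begin{proposition}\label{prop:compatible}
There is an idempotent $e_P=e_A\oplus\bigoplus_i e_i\oplus\mathrm{id}$ of \eqref{eq:split} such that $r\circ e_V=e_P\circ r$ and:
\begin{enumerate}
\item $e_A$ sends non-zero nef classes to non-zero nef classes;
\item $e_i$ is a $q_i$-orthogonal projection;
\item $e_P$ fixes a class $a\in W$ such that $a_A$ is ample, each $a_i$ lies in the positive cone, and $q_i(a_i,E)>0$ for every prime divisor $E$ on $S_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Namikawa \cite{Nam}, deformations of a $\QQ$-factorial terminal projective symplectic variety are locally trivial. Moreover, the Kuranishi space of a $\QQ$-factorial terminalization of $S_{i,0}$ is a finite cover of that of $S_{i,0}$. After a ramified base change of $\Delta$, there is therefore a locally trivial family $\cS_i'$ with a fiberwise small morphism to $\cS_i$. It is topologically trivial, compatibly with the regular loci. So the spaces $\Lambda(S_{i,t})_\QQ=H^2(S'_{i,t},\QQ)$ form a polarizable variation on which $q_i$ is flat.

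Let $e_i$ be the algebraic projector of this variation, and let $e_A$ be that of $H^2(A_t,\QQ)$. The transcendental part of $H^2(S'_{i,t},\QQ)$ is the $q_i$-orthogonal complement of the Hodge classes. This gives (2).

A flat rational section of $\boldsymbol\Lambda_V$ over the disc comes from a class on $\cM^\sm$. Restrict that class to $\cG^\sm$, pull it back to $\cP$, and extend it across codimension at least $3$ to $\cP^\sm$. Using sections of the other factors, restrict it to $\mathcal A$, $\cS_i^\sm$ and $\mathcal Z^\sm$. On each fiber these restrictions are the K\"unneth components, and they define morphisms of Hodge structures.

For $\mathcal A$ and $\cS_i$ we obtain morphisms of variations, which commute with the algebraic projectors. For $\mathcal Z$, semicontinuity gives $H^2(\cO_{Z_t})=0$, so $\Lambda(Z_t)$ has pure type $(1,1)$. Hence $\mathbf T_t$ maps to zero in $\Lambda(Z_t)_\QQ$ for very general $t$. By Lemma \ref{lem:surfaces}(1) it does so at $t=0$. This proves $r\circ e_V=e_P\circ r$.

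For (1), use a polarization of $\mathcal A$ to identify $H^2(A,\RR)$ with the Rosati-symmetric endomorphisms of $H_1(A,\RR)$. Let $R\subset\End(A)_\RR$ be the real endomorphism algebra of a very general fiber. Then $e_A$ is induced by the trace-orthogonal projection onto $R$. If $u$ is nef, then
\[
\tr\bigl(e_A(u)\,zz^\dagger\bigr)=\tr(u\,zz^\dagger)\ge0\qquad(z\in R).
\]
Taking for $z$ the spectral projectors of $e_A(u)$ shows that $e_A(u)$ is nef. Taking $z=1$ shows that it is non-zero if $u$ is.

For (3), take the class of a relatively ample divisor on $\cM$. It is ample on every factor of $P_0$. By the Fujiki relation, $q_i(a_i,E)$ is a positive multiple of the degree of $E$ on $S_{i,0}$.
\end{proof}

In particular $e_P$ preserves $W$ and each summand of \eqref{eq:W}. By Proposition \ref{prop:deligne}, $\delta e_P$ preserves the fixed lattice $r(\Cl(M))$. Thus $e_P|_W$ has bounded denominators with respect to any fixed lattice in $W$.

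\subsection{Reduction theory on the factors}

\begin{lemma}\label{lem:abelian}
There is an ample class $x_A\in W_A\cap\NS(A)$ of bounded volume which is fixed by $e_A$.
\end{lemma}

\begin{proof}
Let $\operatorname{av}\colon\NS(A)_\QQ\to W_A$ be the averaging map of (W1). Choose a fixed $\delta_1>0$ such that $\delta_1e_A\circ\operatorname{av}$ preserves $\NS(A)$. Among the ample classes in $W_A\cap\NS(A)$ fixed by $e_A$, let $x$ have least volume. Such classes exist by Proposition \ref{prop:compatible}(3).

By \cite{PS}, the ample cone of $A$ is covered by the $\Aut(A)$-translates of a cone spanned by finitely many non-zero integral nef classes $w_j$. Write $x=\phi^*\sum\lambda_jw_j$ with $\lambda_j\ge0$.

Suppose that some $\lambda_j\ge2\delta_1$. Then $x-2\delta_1\phi^*w_j$ is nef. The class $w=\delta_1e_A(\operatorname{av}(\phi^*w_j))$ is integral, nef and non-zero, and applying $e_A\circ\operatorname{av}$ shows that $x-2w$ is nef. So $x-w$ is ample, lies in $W_A$, is fixed by $e_A$, and has smaller volume than $x$. This is a contradiction. Hence $\vol(x)\le\vol(2\delta_1\sum w_j)$.
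\end{proof}

We recall three facts about a $\QQ$-factorial terminal projective primitive symplectic variety $S$ of dimension $2k$; see \cite[\S\S2--5]{LMP}. A prime divisor is \emph{exceptional} if its square is negative.
\begin{enumerate}
\item[(S1)] $\Cl(S)$ has signature $(1,*)$. Classes in the positive cone are big. Such a class is movable if it pairs non-negatively with all prime exceptional divisors.
\item[(S2)] The primitive classes on the rays of prime exceptional divisors have bounded square, because the associated reflections are integral. (If $b_2(S)\le4$, there are at most two such rays.)
\item[(S3)] A movable big class $x$ has volume $c_S\,q(x)^k$. This is the Fujiki relation on a birational model where $x$ is nef.
\end{enumerate}

\begin{lemma}\label{lem:symplectic}
For each $J$ there is a class $x_J\in W_J$ with bounded denominator, fixed by $e_P$, whose components are movable and big of bounded volume.
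\end{lemma}

\begin{proof}
Choose $i\in J$ and write $q=q_i$. By (W2) we may regard $W_J$ as a subspace of $\Cl(S_i)_\QQ$, and it suffices to treat the $i$-th component. Put $N=e_i(W_J)\cap\Cl(S_i)$. Its span contains $a_i$, so $N^\perp\subset\Cl(S_i)$ is negative definite.

The orthogonal projection $\pr$ onto $N_\QQ$ is the fixed orthogonal projection onto $W_J$ followed by $e_i$. Its denominator therefore divides a fixed $\delta_2$. This bounds the index of $N\oplus N^\perp$ in $\Cl(S_i)$, and hence the discriminant of $N$. So $N$ belongs to finitely many isometry classes.

Let $\epsilon$ be the primitive class on the ray of a prime exceptional divisor. Then $\delta_2\pr(\epsilon)$ lies in $N$, and its square is at least $\delta_2^2q(\epsilon)\ge-c$, with $c$ fixed by (S2). Consider the chambers into which the positive cone of $N$ is cut by the hyperplanes
\[
\rho^\perp,\qquad \rho\in N,\quad -c\le q(\rho)<0 .
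\]
The positive cone is covered by the translates of one rational polyhedral cone under isometries of $N$. Only finitely many of these hyperplanes meet that cone inside the positive cone \cite[Proposition 3.4]{MY}. So there are finitely many chambers up to isometry, and every open chamber contains an integral class of bounded positive square.

Choose such a class $x$ in a chamber whose closure contains $a_i$. For each $\epsilon$, the linear form $q(-,\epsilon)$ on $N_\RR$ is positive at $a_i$. It either has no zero in the positive cone or defines one of the hyperplanes above. Hence $q(x,\epsilon)>0$. We conclude by (S1) and (S3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:relpol}]
Fix an ample class $h$ on $M$, and let $h_Z\in W_Z$ be the last component of $r(h)$. The class
\[
x=x_A+\sum_Jx_J+h_Z\in W
\]
is fixed by $e_P$. It is movable and big on $P$, of bounded volume. For a fixed $\delta_3>0$ we have $\delta_3x=r(\tilde x)$ with $\tilde x\in\Cl(M)$.

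The class $\delta e_V(\tilde x)\in N_V$ restricts to $\delta\delta_3x$. It is therefore movable and big of bounded volume on $G$, and on $G_0$. After a finite base change it is represented by a Weil divisor on $\cM$. Apply Lemma \ref{lem:volume} to its restriction to $\cG$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bounded}}\label{ss:proofbounded}
We use the following case of \cite[Theorem 1.1]{JJZ}. Fix $n,v,v'$, and consider fibrations $f\colon M'\to Y'$ such that
\begin{itemize}
\item $M'$ is a projective $n$-fold with canonical singularities, and $K_{M'}\sim_{\QQ,Y'}0$;
\item some $f$-ample integral $\QQ$-Cartier divisor has volume at most $v$ on a general fiber;
\item $Y'$ has a very ample divisor $H$ of degree at most $v'$ with $f^*H-K_{M'}$ pseudo-effective.
\end{itemize}
Then the $M'$ are bounded up to isomorphism in codimension one. When $Y'$ is a point, this is \cite[Corollary 1.6]{Bir}.

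Choose $\ell$ such that $\bigoplus_kH^0(X,k\ell K_X)$ is generated in degree one. By invariance of plurigenera and Nakayama's lemma, the corresponding ring of $V$ is generated in degree one and has the same Hilbert function. So the canonical model $Y'$ of $V_{\Kb}$ has a very ample divisor $H$ of fixed degree, whose pull-back to a minimal model is $\QQ$-linearly equivalent to $\ell$ times the canonical class.

If $\kappa(X)=n$, this already bounds $V_{\Kb}$ birationally. Otherwise let $M'$ be the ample model over $Y'$ of the divisor of Proposition \ref{prop:relpol}; it exists by \cite{BCHM}. It satisfies the three conditions, so again the $V_{\Kb}$ are birationally bounded. Stratify the base of a bounding family, resolve, and take relative minimal models using \cite{HMX}. Noetherian induction gives a bounded family containing a terminal minimal model of each $V_{\Kb}$. \qed

\section{Pluricanonical forms and good reduction}\label{sec:hodge}

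\subsection{A growth condition}
Let $\pi\colon C\to\Bb$ be a finite morphism of smooth projective curves. Let $V'$ be a smooth projective $n$-fold over $\CC(C)\subset\Kb$, and let $0\ne s\in H^0(V',mK_{V'})$. On a Zariski open subset $C^\circ\subset C$, put
\[
\|s\|(c)=\Bigl(\int_{V'_c}|s|^{2/m}\Bigr)^{1/2}.
\]
On a resolution $\widetilde V$ of the cyclic cover defined by $s$, the root $\sigma=s^{1/m}$ is a holomorphic $n$-form. After shrinking $C^\circ$, it is a section of the top Hodge bundle of the primitive cohomology of $\widetilde V_c$. Let $\theta$ be the Higgs field, evaluated on $\partial/\partial b$ for a local coordinate $b$ of $B$. Put
\[
u_j=|\theta^j\sigma|\qquad(0\le j\le n),
\]
with the Hodge metric scaled so that $u_0=\|s\|$.

These norms are computed by cup products, so they do not depend on the birational models. They are compatible with finite covers of $C$. Replacing $s$ by $gs^k$, for a rational function $g$ on $C$, multiplies all of them by $|g|^{1/km}$.

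Near a point of $C$ with local parameter $\tau$, write $u\preccurlyeq u'$ if $u\le\bigl|\log|\tau|\bigr|^{k}u'$ for some $k$. The condition that we need is
\begin{equation}\label{eq:growth}
u_j\preccurlyeq u_0\qquad\text{for all }j.
\end{equation}

\begin{lemma}\label{lem:growth}
Suppose that $V'_{\Kb}$ is birational to $V_{\Kb}$, where $V$ has good reduction at $b_0\in B$. Then \eqref{eq:growth} holds at every point over $b_0$.
\end{lemma}

\begin{proof}
This rests on the comparison map of \cite{VZ01,VZ03}. After a finite cover of $C$, we may assume that $V'$ is pulled back from a smooth projective model $\cX$ near $b_0$. Restrict $\cX$ to a disc $\Delta$ and tensor the sequences
\[
0\to db\wedge\Omega^{p-1}_{\cX/\Delta}\to\Omega^p_\cX\to\Omega^p_{\cX/\Delta}\to0
\]
with $\omega_{\cX/\Delta}^{-1}$. Applying $j$ connecting maps to the section $1$ gives a class in $H^j(\cX,\Omega^{n-j}_{\cX/\Delta}\otimes\omega_{\cX/\Delta}^{-1})$. Represent it by a smooth form $\beta_j$ on $\cX$.

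Let $\mu$ be the map from the resolved cyclic cover to $\cX$. Pull-back by $\mu$, followed by multiplication by $s^{1/m}$, maps these twisted sequences to the untwisted ones of the cover. The connecting maps of the latter are $\theta$. So $\theta^j\sigma$ is the Dolbeault class of $s^{1/m}\mu^*\beta_j$ on $\widetilde V_c$.

The norm of this class is at most the $L^2$-norm of any representative, for any K\"ahler metric on $\widetilde V_c$. Use the pull-back of a fixed K\"ahler metric of $\cX$, plus $\varepsilon$ times a K\"ahler metric of $\widetilde V_c$, and let $\varepsilon\to0$. Since $\beta_j$ is bounded near the fiber over $b_0$, we find that $u_j^2$ is at most a constant times $\int|s|^{2/m}$.
\end{proof}

Griffiths' curvature formula for Hodge bundles, together with $|\theta^*\theta^j\sigma|\ge u_j^2/u_{j-1}$, gives
\begin{equation}\label{eq:curv}
\partial_b\partial_{\bar b}\log u_j^2\ \ge\ \frac{u_j^2}{u_{j-1}^2}-\frac{u_{j+1}^2}{u_j^2}
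\end{equation}
wherever $u_j\neq0$. Here $u_{n+1}=0$, and the first term is omitted for $j=0$.

\subsection{A degree bound}
Let $\Omega$ be the sheaf of $1$-forms on $\Bb$ with logarithmic poles along $\Bb\setminus B$.

\begin{lemma}\label{lem:arakelov}
Suppose that \eqref{eq:growth} holds at all points over $B$. Let $D$ be a $\QQ$-divisor on $C$ such that $\|s\|\preccurlyeq|\tau|^{\ord_cD}$ at every $c\in C$. Then $\deg D\le n\deg\pi\cdot\max(0,\deg\Omega)$.
\end{lemma}

\begin{proof}
Over $\Bb\setminus B$, the Higgs field evaluated on $b\,\partial/\partial b$ is bounded in the Hodge metric \cite{Sch}. So \eqref{eq:growth} holds everywhere if we use local frames of $\Omega$.

Let $j$ be maximal with $u_j\not\equiv0$. By \eqref{eq:curv}, the local functions $\log u_j-(\ord_cD)\log|\tau|$ are subharmonic on punctured discs. They are bounded above by a multiple of $\log|\log|\tau||$, so they extend subharmonically. They are the weights of a semipositive singular metric on the $\QQ$-line bundle $j\pi^*\Omega-D$. This bundle therefore has non-negative degree.
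\end{proof}

\subsection{A maximum principle}

\begin{lemma}\label{lem:max}
Let $\overline\Delta=\{|b|\le1\}\subset B$ be a closed coordinate disc. Suppose that $u_j\preccurlyeq1$ for all $j$, at every point over $\overline\Delta$. Then, with $r_0=1/(2n+2)$,
\[
\sup_{|b|\le1}\|s\|^2\ \le\ 2\sup_{r_0\le|b|\le1}\|s\|^2 .
\]
\end{lemma}

\begin{proof}
Let $b_i\in\overline\Delta$ be the branch points of $\pi$ together with the images of $C\setminus C^\circ$. For $\varepsilon>0$ put
\[
h_j=u_j^2\prod_i\bigl(|b-b_i|/2\bigr)^{2\varepsilon}.
\]
These functions are continuous on $\pi^{-1}(\overline\Delta)$ and vanish over the $b_i$. Elsewhere they satisfy \eqref{eq:curv} in place of the $u_j^2$. It suffices to prove the asserted inequality for $h_0$ and then let $\varepsilon\to0$. Rescale all $h_j$ by one constant so that $\max h_0=1$.

Put $\rho=(1-|b|^2)^{-2}$, so that $\partial_b\partial_{\bar b}\log\rho=2\rho$. Put
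\[
d_j=n(n+1)-j(j-1),\qquad c_0=1,\qquad c_j=d_1\cdots d_j .
\]
Let $\lambda$ be the maximum of $\rho^{-1}(h_j/c_j)^{1/j}$ over $1\le j\le n$ and over $\pi^{-1}(\overline\Delta)$. If $\lambda>0$, it is attained for some $j$ at an interior point not lying over any $b_i$. At this point
\[
h_j=c_j(\lambda\rho)^j,\qquad h_{j\pm1}\le c_{j\pm1}(\lambda\rho)^{j\pm1}.
\]
Maximality and \eqref{eq:curv} then give
\[
2j\rho\ \ge\ \partial_b\partial_{\bar b}\log h_j\ \ge\ (d_j-d_{j+1})\lambda\rho=2j\lambda\rho .
\]
Hence $\lambda\le1$, and $h_1\le n(n+1)\rho$ everywhere.

The case $j=0$ of \eqref{eq:curv} gives $\partial_b\partial_{\bar b}h_0\ge-h_1$. For $|b|\le r_0$ we have $\rho<2$, so $h_0+2n(n+1)|b|^2$ is subharmonic there. By continuity this remains true at the points over the $b_i$. If $h_0$ attains its maximum where $|b|<r_0$, it follows that
\[
1\le\max_{|b|=r_0}h_0+2n(n+1)r_0^2\le\max_{|b|=r_0}h_0+\tfrac12 .
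\]
In either case $\max_{r_0\le|b|\le1}h_0\ge\frac12$.
\end{proof}

\subsection{Existence of small forms}

\begin{lemma}\label{lem:small}
Let $\cV\to U$ be a smooth projective family of maximal variation whose fibers have good minimal models, with $U$ integral of positive dimension. After a dominant generically finite base change and shrinking, there are a smooth projective compactification $\Ub$, an effective ample divisor $\Theta$ on $\Ub$, and a non-zero relative $m$-canonical form $s$ with the following property. Locally on $\Ub$, the function $\|s\|^m$ is at most a constant times the absolute value of an equation of $\Theta$.
\end{lemma}

\begin{proof}
By \cite{AK} we may assume that the family is birational to a weakly semistable family $f\colon\overline\cV\to\Ub$, with boundary divisor $\partial\subset\Ub$. By \cite[Theorem 1.1]{Kaw} and \cite[Theorem 3.5]{Vie}, the sheaf $f_*\omega_{\overline\cV/\Ub}^{k}$ is big for some $k$. Since $f$ is equidimensional and $\overline\cV$ is normal, multiplying sections gives
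\[
0\ne s\in H^0\bigl(\overline\cV,\ \omega^m_{\overline\cV/\Ub}\otimes f^*\cO(-\Theta-\partial)\bigr)
\]
for some $m$. In a toric chart, $\omega_{\overline\cV/\Ub}$ is generated by the invariant relative volume form. The fiber integrals of this form grow at most like a power of the logarithm of an equation of $\partial$. The vanishing of $s$ along $\partial$ absorbs this growth.
\end{proof}

\section{Finiteness of the generic fibers}\label{sec:finite}

\subsection{Points of bounded degree}
Let $\cV\to U$ be a smooth projective family over a complex variety. Call $p\in U(\Kb)$ \emph{admissible} if $\cV_p$ is birational to $V_{\Kb}$ for some $V\in\Shaf(B,X)$. Call an infinite sequence of distinct points of $U(\Kb)$ \emph{generic} if every proper closed complex subvariety of $U$ contains only finitely many of them. Any infinite sequence of distinct points has a subsequence which is generic in some integral closed subvariety: take one that is minimal among those containing infinitely many terms.

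\begin{theorem}\label{thm:points}
Suppose that $U$ is integral, that $\cV\to U$ has maximal variation, and that its fibers have good minimal models. Then there is no generic sequence of admissible points of bounded degree over $K$.
\end{theorem}

We first show how to recognize a reduction inside a semistable model.

\begin{lemma}\label{lem:component}
Let $\mathcal W$ be a projective semistable family over a germ of a curve. Suppose that after a finite base change its generic fiber is birational to that of a smooth projective family $\cX$. Let $s$ be a relative $m$-canonical form on $\mathcal W$ which does not vanish identically on a component $E$ of the special fiber. Then $E$ is birational to $X_0$, and $s|_E$ is a pluricanonical form without poles.
\end{lemma}

\begin{proof}
After the base change, $(\mathcal W,W_0)$ is log canonical and $E$ is still a reduced component of $W_0$. Let $\tau$ be a uniformizer. Write $s=\tau^ks_1$, with $s_1$ regular on $\cX$ and non-zero on $X_0$.

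We measure the order of $s\otimes(d\tau/\tau)^m$ along a divisor as a logarithmic pluricanonical form. Computed on $\mathcal W$, this order is non-negative for every divisor. Along $X_0$ it equals $k$, so $k\ge0$. Along $E$ it is zero, and computing on $\cX$ gives
\[
0=k+\ord_E(s_1)+m\bigl(1+a(E,\cX,X_0)\bigr).
\]
All three terms are non-negative. Since $(\cX,X_0)$ is plt, $E$ and $X_0$ define the same valuation and $k=0$. Thus $s|_E=s_1|_{X_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:points}]
Suppose that $(p_i)$ is such a sequence. Then $\dim U>0$. Discarding finitely many terms and lifting the others, we may assume that $\Ub,\Theta,s$ are as in Lemma \ref{lem:small} and that $s$ is non-zero at each $p_i$.

\smallskip
\noindent\textbf{Step 1: a family of curves.}
The point $p_i$ defines an integral curve in $\Bb\times\Ub$ of bounded degree over $\Bb$. Apply Lemmas \ref{lem:growth} and \ref{lem:arakelov} on its normalization, with $D$ the pull-back of $\Theta/m$. This bounds its $\Theta$-degree. So these curves give infinitely many points of a Chow variety.

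Take a positive-dimensional component of the closure of these points, and normalize the universal curve. After shrinking, we obtain a smooth variety $T$, a smooth projective family of curves $\cC\to T$, and morphisms
\[
\pi\colon\cC\to\Bb,\qquad \varphi\colon\cC\to\Ub .
\]
The set $T_0\subset T$ of parameters coming from the $p_i$ is Zariski dense. Below we freely shrink $T$ and replace it by finite covers. We pull back $\cV$ and $s$ by $\varphi$, and we fix $b\in K$ which is a local parameter at $0$.

\smallskip
\noindent\textbf{Step 2: the growth condition holds for general $t$.}
The cyclic cover of $s$ gives a variation of Hodge structure on the complement of a divisor in $\cC$. We may assume that this divisor is a disjoint union of sections. We may also assume that it contains the ramification points of the maps $C_t\to\Bb$ and the zeros and poles of the non-zero $\theta^j\sigma$.

By Schmid's norm estimates \cite{Sch}, near the point of $C_t$ on one of these sections, $u_j$ is comparable to $|\tau|^{\nu_j}$ up to logarithmic factors. Here $\nu_j\in\QQ\cup\{\infty\}$ is the order of the algebraic section $\theta^j\sigma$ in the canonical extension, computed after a local cover making the monodromy unipotent. The canonical extension and its Hodge bundles commute with restriction to transversal curves. So after shrinking $T$, the $\nu_j$ are independent of $t$.

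Lemma \ref{lem:growth}, applied to one $t\in T_0$, now shows that \eqref{eq:growth} holds over $B$ for every $t\in T$.

\smallskip
\noindent\textbf{Step 3: a form that decays in the parameter.}
We may assume that $\pi^{-1}(0)$ is a union of sections of $\cC\to T$. Along each of them, choose a semistable model of $\varphi^*\cV$ over a ramified cover. We may assume that these models restrict to semistable models for every $t$. We may also assume that the components of their special fibers are smooth over $T$ with connected fibers.

Fiber $T$ by curves, and let $T'$ be the geometric generic fiber. Let $\overline\cC{}'$ be a smooth projective model of $\cC|_{T'}$ mapping to $\Bb$, $\Ub$ and the compactification of $T'$. The curves $C_t$ move in $\Bb\times\Ub$, so $\varphi^*\Theta$ has positive degree on the generic fiber of $\overline\cC{}'\to\Bb$. Choose $t_1\in T'$. By Riemann--Roch on that generic fiber, there are $k>0$ and a rational function $g\neq0$ such that
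\begin{equation}\label{eq:g}
\operatorname{div}(g)+k\varphi^*\Theta\ \ge\ C_{t_1}
\end{equation}
away from finitely many fibers of $\pi$. After a finite cover of $T$, the point $t_1$ and the function $g$ spread out, so that $g$ is a rational function on $\cC$.

Let $\alpha$ be the minimum of $\ord_E(gs^k)/\ord_E(b)$ over all components $E$ of the chosen special fibers. For a sufficiently divisible $k'>0$, put
\[
s'=b^{-\alpha k'}(gs^k)^{k'},\qquad m'=mkk' .
\]
This $m'$-canonical form is regular on all the semistable models. It is not identically zero on some component $E$.

\smallskip
\noindent\textbf{Step 4: the family $E\to T$ is birationally constant.}
Shrink $T$ so that $s'|_{E_t}\ne0$ for all $t$. For $t\in T_0$, Lemma \ref{lem:component} shows that $E_t$ is birational to $X$ and that $s'|_{E_t}$ has no poles. By density, $s'|_{E_t}$ has no poles for general $t$.

By \cite[Theorem A]{Ser}, in a projective family of good minimal models the fibers birational to a given good minimal model form a constructible set. Apply this to a relative minimal model of $E\to T$. Since $T_0$ is dense, $E_t$ is birational to $X$ for all $t$ in a dense open set.

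From now on let $T'$ be a general complex fiber of the fibration of $T$ by curves. By countability of the components of the Hilbert scheme, $E|_{T'}$ becomes birational to $X\times T''$ over a finite cover $T''\to T'$. So $s'|_E$ defines a rational map
\[
\psi\colon T''\dashrightarrow H^0(X,m'K_X),\qquad\psi\not\equiv0 .
\]

\smallskip
\noindent\textbf{Step 5: the contradiction.}
Choose a closed coordinate disc around $0$ which contains no other exceptional value for \eqref{eq:g}, and rescale its coordinate to have radius $1$. The preimage in $\overline\cC{}'$ of the annulus $r_0\le|b|\le1$ is compact. By \eqref{eq:g} and Lemma \ref{lem:small}, the function
\[
\eta(t)=\sup_{C_t\cap\{r_0\le|b|\le1\}}\|s'\|^2
\]
is therefore bounded on $T'$, and it tends to $0$ as $t\to t_1$.

For general $t\in T'$, we have $\|s'\|\preccurlyeq1$ at every point of $C_t$ over the disc. Over $b\neq0$ this follows from \eqref{eq:g}. Over $b=0$ it follows from regularity on the semistable models. By Step 2, Lemma \ref{lem:max} applies to $s'$ on $C_t$. Together with Fatou's lemma along $E_t$, it gives
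\[
\int_X|\psi|^{2/m'}\le2\eta(t)
\]
at the points of $T''$ over $t$. So $\psi$ is bounded, hence constant. Letting $t\to t_1$ shows that $\psi=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We use the following observation twice.

\begin{lemma}\label{lem:iso}
A birational map $M_1\dashrightarrow M_2$ of terminal minimal models which sends an ample class in $\Cl(M_1)$ to an ample class in $\Cl(M_2)$ is an isomorphism.
\end{lemma}

\begin{proof}
The map is an isomorphism in codimension one. By the negativity lemma, the two ample classes have numerically equivalent pull-backs to a common resolution. So the two projections contract the same curves.
\end{proof}

Suppose that $V_1,V_2,\dots\in\Shaf(B,X)$ are pairwise non-birational over $\Kb$. By Theorem \ref{thm:bounded}, after passing to a subsequence, they have terminal minimal models $M_i\subset\mathbb P^N_{\Kb}$ with the same $N$ and the same Hilbert polynomial. Let $\mathcal H$ be the locus of normal integral subschemes in the corresponding complex Hilbert scheme.

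Call two points of $\mathcal H$ related if the subschemes are isomorphic by a map preserving the numerical class of a hyperplane. The graphs of such maps have a fixed Hilbert polynomial, so this relation is constructible. Let $Q_i\subset\mathcal H(\Kb)$ be the set of points related to $M_i$. In a fixed projective embedding of $\mathcal H$, the closures of the $Q_i$ have bounded degree.

Each $Q_i$ is stable under $\Gal(\Kb/K)$. Indeed, the $K$-structure of $V_i$ gives a birational map from any Galois conjugate of $M_i$ to $M_i$. It preserves the hyperplane class by Proposition \ref{prop:deligne}(1), so it is an isomorphism by Lemma \ref{lem:iso}. Cutting the closure of $Q_i$ by a general $K$-linear subspace of complementary dimension, we find $p_i\in Q_i$ of bounded degree over $K$.

Pass to a subsequence which is generic in a subvariety $U_1\subset\mathcal H$. Shrink $U_1$ and resolve the universal family. Its fibers have good minimal models by \cite{HMX}. By the definition of variation, after a generically finite base change this family is birational to the pull-back of a smooth projective family $\cV\to U$ of maximal variation, along a dominant map.

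All but finitely many $p_i$ lift to the base change and give admissible points of $U$ of bounded degree. These are distinct, since the $V_i$ are pairwise non-birational. They form a generic sequence, contradicting Theorem \ref{thm:points}. \qed

\subsection{Proof of Corollary \ref{cor:hyp}}
Take $X=\cV_u$. Infinitely many morphisms $(B,0)\to(U,u)$ would give infinitely many admissible $K$-points of $U$. A subsequence is generic in some integral subvariety. By hypothesis the family has maximal variation over that subvariety. This contradicts Theorem \ref{thm:points}. \qed

\section{Finiteness of twists and counter-examples}\label{sec:examples}

\subsection{Proof of Theorem \ref{thm:twists}}
We follow the treatment of polarized twists in \cite{FLTZ22,FLTZ}. If $X$ is of general type, put $K'=K$. Otherwise let $K'$ be the function field of the cover in Proposition \ref{prop:deligne}. By Theorem \ref{thm:main}, it suffices to consider those $V'\in\Shaf(B,X)$ which are birational over $\Kb$ to one fixed $V\in\Shaf(B,X)$.

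A birational map $\chi\colon V'_{\Kb}\dashrightarrow V_{\Kb}$ gives a cocycle $\gamma\mapsto\chi\circ(\chi^\gamma)^{-1}$ on $\Gal(\Kb/K')$. Its class determines $V'$ birationally over $K'$. We claim that it takes values in a finite group $\Phi$ depending only on $V$.

In the general type case take $\Phi=\Bir(V_{\Kb})$. In the other case the cocycle acts trivially on $\Cl$, by Proposition \ref{prop:deligne}(1). By Lemma \ref{lem:iso}, it lies in the group $\Phi$ of automorphisms of a minimal model of $V_{\Kb}$ that act trivially on $\Cl$. This is an algebraic group of finite type. As $V$ is not uniruled, its identity component is an abelian variety of dimension at most $h^1(\cO_V)=0$. This proves the claim.

Choose a finite Galois extension $K''/K'$ whose absolute Galois group acts trivially on $\Phi$. Let $B''$ be the normalization of $B$ in $K''$. Over $K''$ the cocycle is a homomorphism, and we show that it is unramified on $B''$.

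At a point of $B''$ take smooth projective models of $V$ and $V'$. Their special fibers are not ruled. By the Matsusaka--Mumford theorem \cite{MM}, the map $\chi$ specializes, after a finite extension, to a birational map between them. Inertia acts trivially on the special fibers. So the value of the cocycle on an inertia element specializes to the identity. This value is an automorphism of finite order of the local ring at the generic point of the special fiber. It fixes a uniformizer and acts trivially on the residue field, so in characteristic zero it is the identity.

Since $\pi_1(B'')$ is finitely generated, only finitely many homomorphisms occur. The restriction map $H^1(K',\Phi)\to H^1(K'',\Phi)$ has finite fibers, and the theorem follows. \qed

\subsection{Counter-examples}

\begin{example}[Isomorphism classes]
Let $E,E'$ be non-isogenous elliptic curves, let $(B,0)=(E,0)$, and let $0\ne a\in E'$. For $k\ge1$, blow up the constant family $E\times E'\times B$ along the two disjoint sections
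\[
b\mapsto(0,0),\qquad b\mapsto(kb,a).
\]
These smooth projective families all have the same fiber over $0$. An isomorphism between two geometric generic fibers descends to $(E\times E')_{\Kb}$. The underlying group automorphism matches, up to sign, the differences of the two blown-up points. There are only finitely many group automorphisms, so infinitely many isomorphism classes occur. Thus Theorem \ref{thm:main} fails for isomorphism classes, even for smooth projective families with a fixed fiber.
\end{example}

\begin{example}[Fields of definition]
Let $B$ be projective of positive genus. Let $X=E$ be an elliptic curve with $\Hom(\operatorname{Jac}B,E)=0$. The Kummer sequence embeds $\Hom(\pi_1(B),E[k])$ in $H^1(B,E)\subset H^1(K,E)$. So there are smooth projective $E$-torsors over $B$ of every order $k$, each with fiber $E$ over $0$. Their orders remain unbounded over any fixed finite extension of $K$. Thus the conclusion of Theorem \ref{thm:twists} fails for this $X$.
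\end{example}

\end{document}
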